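\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{\hspace{\parindent}\bf Theorem}[section]
\newtheorem{Lemma}{\hspace{\parindent}\bf Lemma}[section]
\newtheorem{Proposition}{\hspace{\parindent}\bf Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\qed}{\hfill$\square$\vspace{0.3cm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}

\begin{document}

\title{\textbf{Hilbert's nineteenth problem\\ for degenerate nonlocal functionals}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Lipschitz minimizers of the nonlocal functional
\[
\int_{\R^N}\int_{\Sp}\int_0^\infty F\Big(\frac{u(x+\rho\theta)-u(x)}{\rho},\theta\Big)\,\rho^{1-\sigma}\,d\rho\, d\mu(\theta)\,dx,\qquad 0<\sigma<2,
\]
are $C^1$, in every dimension, as soon as $F$ is strictly convex and $C^{1,1}$ in its first variable and the measure $\mu$ is not carried by a hyperplane. No restriction is placed on where, or how fast, the second derivative of $F$ vanishes, and $\mu$ may be singular. The result extends to the associated parabolic equations with rough coefficients. Under a doubling condition on $F$ the gradient is H\"older continuous. This covers the fractional $p$-Laplacian, $2\le p<2/(1-s)$, with an arbitrary spectral measure, and in particular the orthotropic one. An example shows that $C^{1,1}$ cannot be replaced by $C^{1,\beta}$ for any $\beta<1$.
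\end{abstract}

\vskip 0.5cm

\noindent{\makebox[1in]\hrulefill}\newline
2020 \textit{Mathematics Subject Classification.} 35R11, 35B65, 49N60, 35K65, 35J70.

\newpage

\section{Introduction and main results}\label{sect-intro}

This paper deals with the continuity of the spatial gradient of Lipschitz solutions to
\begin{equation}\label{eq:P}\tag{P}
\partial_tu+\mathcal{L}u=f\qquad\text{in }\Omega\times I,
\end{equation}
where $\Omega\subset\R^N$ is open, $N\ge1$, and $I$ is an open interval. Stationary solutions are included. Given $\sigma\in(0,2)$ and a finite Borel measure $\mu$ on $\Sp$, we write
\[
z=\rho\theta,\qquad d\nu(z)=\frac{d\rho}{\rho^{1+\sigma}}\,d\mu(\theta),\qquad
\Delta_zu(x)=u(x+z)-u(x),\qquad D_zu=\frac{\Delta_zu}{|z|}.
\]
The operator is, formally,
\begin{equation}\label{eq:L}
\mathcal{L}u(x)=\text{P.V.}\int\big(G(D_zu(x-z),z,t)-G(D_zu(x),z,t)\big)\,|z|\,d\nu(z);
\end{equation}
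the weak formulation is given in Section~\ref{sect-prelim}. Solutions are defined in $\R^N\times I$ and have Lipschitz constant $L$ in $x$, so only the values $G(r,z,t)$ with $|r|\le L$ matter. We take $G$ Borel measurable, with $G(0,z,t)=0$ and
\begin{equation}\label{eq:HG}\tag{$\text{\rm H}_G$}
\mathbf{1}_{\{|z|\le R_0\}}\int_{r_1}^{r_2}\lambda(r,\theta)\,dr\le G(r_2,z,t)-G(r_1,z,t)\le\Lambda(r_2-r_1)
\end{equation}
for $-L\le r_1<r_2\le L$. Here $\Lambda\ge1$, $R_0\in(0,\infty]$, and $\lambda$ is a Borel function with values in $[0,\Lambda]$. The only ellipticity that we require is strict monotonicity in enough directions. If $\Sigma$ is the set of those $\theta\in\Sp$ such that $\int_J\lambda(r,\theta)\,dr>0$ for every nondegenerate interval $J\subset[-L,L]$, we ask that
\begin{equation}\label{eq:Hl}\tag{$\text{\rm H}_\lambda$}
\mu(\Sigma\setminus H)>0\qquad\text{for every hyperplane }H\text{ through the origin.}
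\end{equation}
Thus $\partial_rG$ may vanish to infinite order, on a nowhere dense set of positive measure that changes with the direction. No continuity in $z$ or $t$ is assumed.

Two examples correspond to $G=|r|^{p-2}r$ and $\sigma=2-p(1-s)$, with $2\le p<2/(1-s)$. If $\mu$ is the surface measure, $\mathcal{L}$ is a multiple of the fractional $p$-Laplacian. If $\mu=\sum_i\delta_{e_i}$, it is the orthotropic fractional $p$-Laplacian, in which points interact only along the coordinate directions.

When $G=a(z)\,\partial_rF(r,\theta)$, the operator is the first variation of
\begin{equation}\label{eq:J}
\mathcal{J}(u)=\int_{\R^N}\int F(D_zu(x),\theta)\,a(z)\,|z|^2\,d\nu(z)\,dx,
\end{equation}
a nonlocal counterpart of $\int F(\nabla u)$. The step from Lipschitz to $C^1$ is the core of Hilbert's nineteenth problem, and one wants to know whether strict convexity suffices to take it. To our knowledge this was open for~\eqref{eq:J} for integrands with a general degeneracy, and even for powers $p>2$ when $\mu$ is singular. Our first result gives a positive answer. We put $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^\sigma,t_0]$.

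\begin{Theorem}\label{th:cont}
Assume~\eqref{eq:HG} and~\eqref{eq:Hl}. Let $u$ be a weak solution to~\eqref{eq:P}, where $u$ and $f$ have Lipschitz constants $L$ and $A$ in $x$. Then $\nabla u$ exists and is continuous in $\Omega\times I$. Moreover, there is a modulus of continuity $\varpi$, depending only on $N,\sigma,L,\Lambda,\lambda$ and $\mu$, such that
\begin{equation}\label{eq:modulus}
\osc_{Q_r(x_0,t_0)}\nabla u\le\varpi(r/r_0),\qquad 0<r\le r_0,
\end{equation}
whenever $Q_{r_0}(x_0,t_0)\subset\Omega\times I$, $r_0\le R_0$ and $Ar_0^\sigma\le L$.
\end{Theorem}

\noindent\emph{Remarks. } (i) Letting $r_0\to\infty$ we get a Liouville theorem: if $R_0=\infty$ and $f=0$, every Lipschitz solution in $\R^N\times(-\infty,0)$ has constant gradient.

\noindent(ii) Some strict convexity is necessary. If $F=(|r|-1)_+^2$, every $1$-Lipschitz function minimizes~\eqref{eq:J}.

\noindent(iii) The Lipschitz bound is a hypothesis, as is customary for degenerate functionals, since we impose no growth conditions. Theorem~\ref{th:min} contains a case in which it holds automatically, and another one in which it is only needed locally.

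\medskip

For local functionals with a smooth and uniformly convex integrand the problem was solved by De Giorgi~\cite{DG} and Nash~\cite{Nash}. For strictly convex integrands there are positive results under assumptions on the degeneracy set, see~\cite{DSS,CF,Mooney}. However, Mooney~\cite{Mooney} constructed a Lipschitz minimizer in $\R^4$ which is not $C^1$, for an integrand with unbounded second derivatives. We refer to the survey~\cite{Mooney-survey}. Local orthotropic equations $\sum_i\partial_iG_i(\partial_iu)=0$ were treated in the plane, for powers, in~\cite{BB}. They have been treated very recently in higher dimensions in~\cite{GLWZ}, when each $G_i'$ vanishes only at the origin.

The nonlocal theory begins with Caffarelli, Chan and Vasseur~\cite{CCV}, who obtained $C^{1,\alpha}$ regularity in the uniformly convex case; see also~\cite{DKLN,BLS}. The closest works to ours are those of Giovagnoli, Jesus and Silvestre, who proved $C^{1,\alpha}$ estimates for the fractional $p$-Laplacian with $2\le p<2/(1-s)$, first for the elliptic equation~\cite{GJS} and then for the parabolic one~\cite{GJS2}. The singular range $sp>p-1$, $p<2$, was treated by Zhang~\cite{Zhang}, who also proves a Liouville theorem, and the full elliptic range by Lee, Ok and Song~\cite{LOS}. Double phase equations are considered in~\cite{FZ}. In all these papers the kernel charges every direction, and the nonlinearity is uniformly elliptic or modelled on powers. For singular kernels there is a linear theory~\cite{ROS,CK}. For the orthotropic fractional $p$-Laplacian, Chaker and Kim~\cite{ChKim} proved the H\"older continuity of the solution itself.

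Our second result gives H\"older continuity of the gradient when $\lambda$ is comparable to $\partial_rG$ and satisfies a doubling condition. We assume that, for some $q\ge1$,
\begin{equation}\label{eq:Hl'}\tag{$\text{\rm H}_\lambda'$}
\begin{array}{l}
\displaystyle G(r_2,z,t)-G(r_1,z,t)\le\Lambda\int_{r_1}^{r_2}\lambda(r,\theta)\,dr,\\[12pt]
\displaystyle\int_{J'}\lambda(r,\theta)\,dr\ge\frac{|J|}{\Lambda}\Big(\frac{|J'|}{|J|}\Big)^{q}\,\esssup_{J}\lambda(\cdot,\theta),
\end{array}
\end{equation}
for all $-L\le r_1<r_2\le L$ and all intervals $J'\subset J\subset[-L,L]$. The second line holds, with suitable $q$ and $\Lambda$, if $\lambda=|r|^{p(\theta)-2}$ with $p(\theta)\ge2$ bounded. It also holds if the functions $\lambda(\cdot,\theta)$ are nonnegative polynomials of bounded degree.

\begin{Theorem}\label{th:holder}
If in addition~\eqref{eq:Hl'} holds, then~\eqref{eq:modulus} is true with $\varpi(s)=Cs^\alpha$. The exponent $\alpha\in(0,1)$ depends only on $N,\sigma,\Lambda$ and $q$.
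\end{Theorem}

In particular, Lipschitz solutions of the elliptic and parabolic fractional $p$-Laplace equations, $2\le p<2/(1-s)$, have H\"older continuous gradient for every spectral measure that spans $\R^N$, with an exponent independent of that measure. For the surface measure, the results in~\cite{GJS,GJS2,LOS} are stronger in other respects: they assume no Lipschitz bound, and~\cite{LOS} allows $p<2$.

Both theorems rest on an oscillation reduction for a directional derivative $v=\partial_eu$, which is proved in Section~\ref{sect-osc}. As in~\cite{CCV}, we differentiate the equation and use the ``good term'' of the energy inequality, which couples the sets $\{v>k\}$ and $\{v<k\}$. From~\cite{GJS} we take the idea of estimating this term along rays, with no coercivity estimate, and of iterating on the measure of the level sets.

The difficulty with a general $G$ is the following. To conclude that $v$ stays at a distance $\delta$ from its supremum, De Giorgi's lemma requires a level set to have measure smaller than a threshold. This threshold may tend to zero arbitrarily fast with $\delta$, so one cannot reach it by moving the level. We keep the level fixed and move the scale instead. The good term is linear in the truncation, while the localization errors are quadratic. Hence the truncation loses a large factor at each scale at which the slope of $u$ is far from the supremum of $v$. After possibly replacing $u$ by $-u$, this happens at half of the scales at least, and the number of scales can be chosen after $\delta$. This argument is purely nonlocal, and our constants degenerate as $\sigma\to2$.

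Theorem~\ref{th:cont} follows in Section~\ref{sect-cont} by iterating with constants that depend on the oscillation, as is done for nonlocal filtration equations in~\cite{AC,dPQR}. For Theorem~\ref{th:holder}, proved in Section~\ref{sect-holder}, we cut successive caps from a convex set that contains the gradient; compare~\cite{DSS,Mooney-survey}. At each step we normalize this set by John's lemma, in the manner of~\cite{Caffarelli}, and use an intrinsic time scale~\cite{DiB}. The cut is made in a direction in which the normalized operator is not weak.

Finally, in Section~\ref{sect-min} we return to the functional~\eqref{eq:J}. We assume that $F$ and $a$ are Borel functions and that
\begin{equation}\label{eq:HF}\tag{$\text{\rm H}_F$}
\left\{
\begin{array}{l}
F(\cdot,\theta)\text{ is strictly convex and }C^1,\quad F(0,\theta)=\partial_rF(0,\theta)=0,\\[3pt]
\partial_rF(\cdot,\theta)\text{ is locally Lipschitz, uniformly in }\theta,\\[3pt]
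\Lambda^{-1}\mathbf{1}_{\{|z|\le1\}}\le a(z)\le\Lambda,\\[3pt]
\mu\text{ is not carried by a hyperplane through the origin.}
\end{array}
\right.
\end{equation}

\begin{Theorem}\label{th:min}
Assume~\eqref{eq:HF}.
\begin{itemize}
\item[\rm(a)] Every local minimizer of $\mathcal{J}$ in $\Omega$ which is Lipschitz in $\R^N$ belongs to $C^1(\Omega)$. If $\Omega=\R^N$ and $a\ge\Lambda^{-1}$ everywhere, it is affine.
\item[\rm(b)] If $g$ is Lipschitz and compactly supported, then $\mathcal{J}(u)+\frac12\|u-g\|_2^2$ has a unique minimizer in $L^2(\R^N)$, and it belongs to $C^1(\R^N)$.
\item[\rm(c)] If $\mu$ is the surface measure, $a\equiv1$ and $\partial_rF\in C^1(\R\times\Sp)$, then every bounded local minimizer in $\Omega$ which is locally Lipschitz in $\Omega$ belongs to $C^1(\Omega)$.
\end{itemize}
In the three cases the gradient is locally H\"older continuous if $\partial_r^2F$ satisfies the second condition in~\eqref{eq:Hl'} on every bounded interval.
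\end{Theorem}

The upper bound on $\partial_r^2F$ cannot be dropped, even for uniformly convex integrands.

\begin{Theorem}\label{th:example}
Let $N=2$, $\mu=\delta_{e_1}+\delta_{e_2}$, $0<\sigma<1$, $0<\beta\le1-\sigma$, and
\[
F(r,e_1)=\frac{|r|^{1+\beta}}{1+\beta},\qquad F(r,e_2)=\frac{r^2}{2}.
\]
There are a coefficient $a$ as in~\eqref{eq:HF} and a Lipschitz function $u$ in $\R^2$ which is a local minimizer of $\mathcal{J}$ in a neighbourhood of the origin and coincides with $|x_2|$ there.
\end{Theorem}

We do not know whether Theorem~\ref{th:min} holds for $C^{1,\beta}$ integrands when $\beta>1-\sigma$.

\section{Preliminaries}\label{sect-prelim}

Let $f$ be measurable, locally bounded and Lipschitz in $x$. A continuous function $u:\R^N\times I\to\R$, with Lipschitz constant $L$ in $x$, is a \emph{weak solution} to~\eqref{eq:P} if
\begin{equation}\label{eq:weak}
\iint(u\,\partial_t\varphi+f\varphi)=\lim_{R\to\infty}\int_I\int_{|z|<R}\int_{\R^N}G(D_zu,z,t)\,\Delta_z\varphi\;|z|\,dx\,d\nu(z)\,dt
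\end{equation}
for every $\varphi\in C_c^\infty(\Omega\times I)$. For each $R$ the integral converges absolutely, because $\sigma<2$. The limit is only needed when $\sigma\le1$.

Replacing $u$, $f$, $G$ and $\lambda$ by $u/L$, $f/L$, $G(Lr,z,t)/L$ and $\lambda(Lr,\theta)$, we may take $L=1$. The function
\begin{equation}\label{eq:scaling}
u_\ell(x,t)=\ell^{-1}u(\ell x,\ell^\sigma t),\qquad\ell>0,
\end{equation}
solves an equation of the same type, with the same $\Lambda,\lambda$ and $\mu$, and with $R_0$ and $A$ replaced by $R_0/\ell$ and $A\ell^\sigma$. Hence, in the proofs of Theorems~\ref{th:cont} and~\ref{th:holder} we may assume
\begin{equation}\label{eq:normal}
(x_0,t_0)=(0,0),\qquad L=r_0=1,\qquad A\le1\le R_0.
\end{equation}
We write $Q_r=Q_r(0,0)$.

We only use the equation through its differences. Let $\xi\in\R^N$, and suppose that $\varphi$ and $\varphi(\cdot-\xi,\cdot)$ are test functions. Subtracting the two identities~\eqref{eq:weak}, we find that $V=\Delta_\xi u$ satisfies
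\begin{equation}\label{eq:diff}
\iint(V\partial_t\varphi+\varphi\,\Delta_\xi f)=\iiint K\,\Delta_zV\,\Delta_z\varphi\,dx\,d\nu(z)\,dt,
\end{equation}
where
\[
K(x,z,t)=\frac{G(D_zu(x+\xi,t),z,t)-G(D_zu(x,t),z,t)}{D_zu(x+\xi,t)-D_zu(x,t)}\in[0,\Lambda],
\]
and $K=0$ if the denominator vanishes. The integral is now absolutely convergent, since $V$ is bounded and Lipschitz in $x$. If $E$ is a set of jumps bounded away from the origin, we may remove it from the right-hand side of~\eqref{eq:diff}, provided we add to $\Delta_\xi f$ the function
\begin{equation}\label{eq:far}
\int_E\big(K(x,z,t)\,\Delta_zV(x,t)-K(x-z,z,t)\,\Delta_zV(x-z,t)\big)\,d\nu(z).
\end{equation}

The directions in which we differentiate will be selected by means of a covering lemma.

\begin{Lemma}\label{lem:cover}
Let $m$ be a finite Borel measure on $\Sp$, and put
\[
m_*(e)=\inf_{0<s\le1}s^{-N}m(B_s(e)),\qquad e\in\Sp.
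\]
Then $m(\{m_*<c\})\le C_Nc$ for every $c>0$. In particular, $m_*>0$ $m$-almost everywhere.
\end{Lemma}

\noindent\emph{Proof. } The infimum can be taken over rational radii, so $m_*$ is a Borel function. Each point of $\{m_*<c\}$ is the centre of a ball of radius $s\le1$ whose measure is less than $cs^N$. By Besicovitch's theorem~\cite[Theorem~2.7]{Mattila}, the set is covered by a bounded number of disjoint families of such balls. They are contained in $B_2$, so $\sum s^N\le2^N$ for each family.
\qed

\section{Oscillation reduction}\label{sect-osc}

In this section we fix $e\in\Sp$, a measure $\mu$ with $\mu(\Sp)\le\Lambda_1$, and a Borel function $\lambda:[-1,1]\times\Sp\to[0,\Lambda_1]$. We assume that there are an exponent $q\ge1$, a function $\Gamma$ on $[-1,1]$, and a positive nondecreasing function $\psi$ on $(0,2]$ such that
\begin{equation}\label{eq:dir}
\begin{array}{c}
\displaystyle\int_{B_s(e)}\int_{r_1}^{r_2}\lambda(r,\theta)\,dr\,d\mu(\theta)\ge s^N\big(\Gamma(r_2)-\Gamma(r_1)\big)^q,\\[14pt]
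\psi(r_2-r_1)\le\Gamma(r_2)-\Gamma(r_1)\le r_2-r_1,
\end{array}
\end{equation}
for $0<s\le1$ and $-1\le r_1<r_2\le1$. Constants $c$ and $C$ depend only on $N,\sigma,\Lambda_1$ and $q$.

\medskip

\noindent\emph{Notation. } $\widehat Q_R=B_{3R}\times(-R^\sigma,0]$, $\;v=\partial_eu$, $\;v_h=D_{he}u$.

\medskip

We say that $u\in\mathcal{S}(R)$ if $u$ is continuous in $\widehat Q_R$ and $1$-Lipschitz in $x$, and if for every $h\in(0,R]$
\begin{equation}\label{eq:class}
\iint(v_h\,\partial_t\varphi+f_h\varphi)=\iiint_{|z|\le R}K_h\,\Delta_zv_h\,\Delta_z\varphi\,dx\,d\nu(z)\,dt
\end{equation}
for all smooth $\varphi$ with compact support in the interior of $Q_R$. Here $f_h$ and $K_h$ are required to satisfy $|f_h|\le\Lambda_1R^{-\sigma}$, $0\le K_h\le\Lambda_1$, and
\begin{equation}\label{eq:Klower}
K_h(x,z,t)\ge\frac1{r_2-r_1}\int_{r_1}^{r_2}\lambda(r,\theta)\,dr\quad\text{if }r_1=D_zu(x,t)\ne r_2=D_zu(x+he,t).
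\end{equation}
If $u\in\mathcal{S}(R)$, then $u_\ell\in\mathcal{S}(R/\ell)$. Also, $-u$ belongs to the class defined by $\lambda(-r,\theta)$, which satisfies~\eqref{eq:dir} with $-\Gamma(-r)$ in place of $\Gamma(r)$ and the same $\psi$.

We start with the energy inequality. The good term at level $k$ involves
\[
\mathcal{N}_k(x,t)=\int_{|z|\le R}\lambda(D_zu(x,t),\theta)\,\big(k-v(x+z,t)\big)_+\,d\nu(z).
\]

\begin{Lemma}\label{lem:energy}
Let $u\in\mathcal{S}(R)$, $1\le r<r'\le\min\{2r,R/2\}$ and $k\in[-1,1]$. If $w=(v-k)_+\le\delta$ almost everywhere in $\widehat Q_R$, then
\begin{equation}\label{eq:energy}
\sup_{-r^\sigma<t<0}\int_{B_r}w^2(\cdot,t)+\iint_{Q_r}w\,\mathcal{N}_k\le C\Big(\frac r{r'-r}\Big)^2\big(\delta r^{-\sigma}+R^{-\sigma}\big)\iint_{Q_{r'}}w.
\end{equation}
\end{Lemma}

\noindent\emph{Proof. } Take a Lipschitz function $0\le\zeta\le1$, equal to $1$ in $Q_r$ and vanishing if $|x|\ge r'$ or $t\le-(r')^\sigma$, with $|\nabla\zeta|\le1/(r'-r)$ and $|\partial_t\zeta|\le Cr^{1-\sigma}/(r'-r)$. Put $w_h=(v_h-k)_+$ and $\bar w_h=(k-v_h)_+$. For fixed $h$ the function $v_h$ is Lipschitz in $x$, and~\eqref{eq:class} shows that $\partial_tv_h\in L^2(-R^\sigma,0;H^{-1}(B_R))$. We may therefore use $w_h\zeta^2$ as a test function and apply the chain rule in time. Omitting $t$, we have the identity
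\[
\begin{array}{rl}
\Delta_zv_h\,\Delta_z(w_h\zeta^2)=&\!\!\big(\Delta_z(w_h\zeta)\big)^2-w_h(x)\,w_h(x+z)\,(\Delta_z\zeta)^2\\[4pt]
&\!\!+\,(w_h\zeta^2)(x)\,\bar w_h(x+z)+(w_h\zeta^2)(x+z)\,\bar w_h(x).
\end{array}
\]
We discard the first and the last terms on the right. For every $t_1<0$ this gives
\begin{equation}\label{eq:energy-h}
\begin{array}{l}
\displaystyle\frac12\int(w_h\zeta)^2(\cdot,t_1)+\iiint_{t<t_1,\,|z|\le R}K_h\,(w_h\zeta^2)(x)\,\bar w_h(x+z)\\[12pt]
\displaystyle\quad\le\Lambda_1\iiint_{|z|\le R}w_h(x)\,w_h(x+z)\,(\Delta_z\zeta)^2+\iint_{Q_{r'}}\big(w_h^2|\partial_t\zeta|+\Lambda_1R^{-\sigma}w_h\big).
\end{array}
\end{equation}

Now let $h\to0$. For each $t$ we have $v_h\to v$ almost everywhere, so the right-hand side converges by dominated convergence. In the limit of the triple integral one of the points $x$, $x+z$ lies in $B_{r'}$, and we bound the value of $w$ at the other one by $\delta$. Since
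\[
\int\min\Big\{1,\frac{|z|^2}{(r'-r)^2}\Big\}\,d\nu(z)\le C(r'-r)^{-\sigma}\le C\Big(\frac r{r'-r}\Big)^2r^{-\sigma},
\]
the limit is bounded by the right-hand side of~\eqref{eq:energy}.

On the left of~\eqref{eq:energy-h} we use Fatou's lemma. Fix $z$ and $t$. The derivative in the direction $e$ of the Lipschitz function $x\mapsto D_zu(x,t)$ is $\Delta_zv/|z|$, and it vanishes almost everywhere on the preimage of any null set. Hence, for almost every $x$ with $v(x)>k>v(x+z)$, the number $D_zu(x)$ is a Lebesgue point of $\lambda(\cdot,\theta)$, and $D_zu(x+he)\ne D_zu(x)$ for small $h$. At such points~\eqref{eq:Klower} yields $\liminf_{h\to0}K_h\ge\lambda(D_zu(x),\theta)$, and~\eqref{eq:energy} follows.
\qed

The next lemma bounds the good term from below. If the slope of $u$ along a ray starts above an interval and ends below it, then it has to cross the part of the interval where $\lambda$ is positive.

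\begin{Lemma}\label{lem:ray}
Let $u\in\mathcal{S}(R)$, $0<\ell\le R$, $-1\le k'<k\le1$ and $\gamma=\Gamma(k)-\Gamma(k')$. For almost every $(x,t)\in Q_R$ such that
\[
v(x,t)>k,\qquad D_{\ell e}u(x,t)\le k'+\gamma/8,
\]
we have $\mathcal{N}_k(x,t)\ge c\,\gamma^{N+1+q}\ell^{-\sigma}$.
\end{Lemma}

\noindent\emph{Proof. } We omit $t$. By Fubini's theorem we may assume that $u$ is differentiable at $x$, and at $x+z$ for $\nu$-almost every $|z|\le R$. Let $\varepsilon=\gamma/8$, $r_1=k'+2\varepsilon$ and $r_2=k-2\varepsilon$. Then $r_1<r_2$ and $\Gamma(r_2)-\Gamma(r_1)\ge\gamma/2$.

For $|\theta-e|<\varepsilon$ put $d(\rho)=D_{\rho\theta}u(x)$. This function is locally Lipschitz in $(0,\ell]$, with
\[
d(0^+)=\nabla u(x)\cdot\theta>r_2,\qquad d(\ell)\le D_{\ell e}u(x)+\varepsilon\le r_1.
\]
Let $E$ be the set of $\rho\in(0,\ell)$ at which $r_1<d<r_2$ and $d'<0$. The change of variables formula gives
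\[
\int_E\lambda(d(\rho),\theta)\,|d'(\rho)|\,d\rho\ge\int_{r_1}^{r_2}\lambda(r,\theta)\,dr.
\]
For $\mu$-almost every $\theta$ and almost every $\rho$ we have $\rho\, d'(\rho)=\nabla u(x+\rho\theta)\cdot\theta-d(\rho)$. Thus $|d'|\le2/\rho$, and on $E$ we get $v(x+\rho\theta)<r_2+\varepsilon=k-\varepsilon$. Therefore
\[
\int_0^\ell\lambda(d(\rho),\theta)\,\big(k-v(x+\rho\theta)\big)_+\frac{d\rho}{\rho^{1+\sigma}}\ge\frac{\varepsilon}{2\ell^\sigma}\int_{r_1}^{r_2}\lambda(r,\theta)\,dr.
\]
We conclude by integrating over $\theta\in B_\varepsilon(e)$ and using~\eqref{eq:dir} with $s=\varepsilon$.
\qed

This estimate replaces Sobolev's inequality in De Giorgi's iteration. The levels are spaced according to $\Gamma$, so that the degeneracy of $\lambda$ affects only the size of the threshold.

\begin{Lemma}\label{lem:DG}
There are $c_0,\kappa>0$, depending only on $N,\sigma,\Lambda_1$ and $q$, with the following property. If $u\in\mathcal{S}(R)$, $R\ge4$, $-1\le k'<k\le1$ and
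\[
|\{v>k'\}\cap Q_2|\le c_0\big(\Gamma(k)-\Gamma(k')\big)^\kappa,
\]
then $v\le k$ almost everywhere in $Q_1$.
\end{Lemma}

\noindent\emph{Proof. } Let $\gamma=\Gamma(k)-\Gamma(k')\le2$. Define $k_n\in[k',k)$ by $\Gamma(k_n)=\Gamma(k)-2^{-n}\gamma$, and put
\[
\gamma_n=2^{-n-1}\gamma,\qquad r_n=1+2^{-n},\qquad Y_n=|\{v>k_n\}\cap Q_{r_n}|.
\]
Observe that $k_{n+1}-k_n\ge\gamma_n$, and that $Y_n$ is nonincreasing. We may assume $Y_n>0$. Lemma~\ref{lem:energy}, at level $k_n$ and with $\delta=2$, implies
\[
|\{v(\cdot,t)>k_{n+1}\}\cap B_{r_{n+1}}|\le b:=C4^n\gamma_n^{-2}Y_n,\qquad -r_{n+1}^\sigma<t<0.
\]
Let $\varepsilon=\gamma_{n+1}/32$, and define $\ell$ by $2b/|B_{\varepsilon\ell}|=\gamma_{n+1}/16$. Then
\begin{equation}\label{eq:ell}
\ell^N\le C^{n+1}\gamma^{-N-3}Y_n.
\end{equation}

Suppose first that $\ell\le2^{-n-3}$, and let $(x,t)\in Q_{r_{n+2}}$, $t<0$. The balls $B_{\varepsilon\ell}(x+se)$, $0<s<\ell$, lie in $B_{r_{n+1}}$. Since $D_{\ell e}u$ has Lipschitz constant $2/\ell$, averaging it over $B_{\varepsilon\ell}(x)$ we get
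\[
D_{\ell e}u(x,t)\le2\varepsilon+\frac1{\ell\,|B_{\varepsilon\ell}|}\int_0^\ell\int_{B_{\varepsilon\ell}(x+se)}v(y,t)\,dy\,ds\le2\varepsilon+k_{n+1}+\frac{2b}{|B_{\varepsilon\ell}|}.
\]
The last expression equals $k_{n+1}+\gamma_{n+1}/8$. By Lemma~\ref{lem:ray},
\[
\mathcal{N}_{k_{n+2}}\ge c\,\gamma_{n+1}^{N+1+q}\ell^{-\sigma}\quad\text{almost everywhere in }\{v>k_{n+2}\}\cap Q_{r_{n+2}}.
\]
Lemma~\ref{lem:energy}, now at level $k_{n+2}$ and with radii $r_{n+3}<r_{n+2}$, gives
\[
c\,\gamma_{n+2}\,\gamma_{n+1}^{N+1+q}\,\ell^{-\sigma}\,Y_{n+3}\le C4^nY_{n+2}.
\]
Hence $Y_{n+3}\le C^{n+1}\gamma^{-N-2-q}\ell^\sigma Y_n$. If $\ell>2^{-n-3}$ this inequality is also true, with a larger $C$, because $Y_{n+3}\le Y_n$.

Together with~\eqref{eq:ell}, this yields
\[
Y_{n+3}\le C^{n+1}\gamma^{-\kappa\sigma/N}\,Y_n^{1+\sigma/N}
\]
for some $\kappa=\kappa(N,\sigma,q)$. By the standard iteration lemma, $Y_{3j}\to0$ if $Y_0\le c_0\gamma^\kappa$.
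\qed

We also need to know that the slope over a long segment is almost constant in a comparatively small cylinder.

\begin{Lemma}\label{lem:slope}
Let $u\in\mathcal{S}(R)$, $0<\ell\le R/2$ and $0<\varepsilon<1$. Then
\[
|D_{\ell e}u(x,t)-D_{\ell e}u(0,0)|\le C\varepsilon^{\sigma/2},\qquad(x,t)\in Q_{\varepsilon\ell}.
\]
\end{Lemma}

\noindent\emph{Proof. } By scaling we may take $\ell=1$ and $R\ge2$. The function $v_1$ satisfies $|\Delta_zv_1|\le2\min\{|z|,1\}$. Let $\phi$ be a standard mollifier supported in $B_s$, $s<1$, so that $\|\Delta_z\phi\|_1\le C\min\{|z|/s,1\}$. From~\eqref{eq:class},
\[
\Big|\frac d{dt}\int v_1\phi\Big|\le\frac Cs\int\min\{|z|^2,1\}\,d\nu(z)+C\le\frac Cs.
\]
Since $v_1$ differs from its mean against $\phi$ by at most $2s$ at the origin, we obtain $|v_1(x,t)-v_1(0,0)|\le2|x|+4s+C|t|/s$. Now take $s=\varepsilon^{\sigma/2}\ge\varepsilon$.
\qed

We can now prove the main estimate.

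\begin{Proposition}\label{pro:osc}
For every $\omega\in(0,2]$ there are $\delta\in(0,\omega/2]$ and $R\ge4$, depending only on $\omega,N,\sigma,\Lambda_1,q$ and $\psi$, such that the following holds. Let $u\in\mathcal{S}(R)$ satisfy $m\le v\le M$ almost everywhere in $\widehat Q_R$, where $m,M\in[-1,1]$ and $M-m\ge\omega$. Then
\[
\text{either}\quad v\le M-\delta\ \text{ a.e. in }Q_1,\qquad\text{or}\quad v\ge m+\delta\ \text{ a.e. in }Q_1.
\]
\end{Proposition}

\noindent\emph{Proof. } \textsc{Choice of the constants. } We choose them in the order $\varepsilon$, $\delta$, $n$, $R$. Let $\varepsilon\in(0,1/2)$ be such that the bound in Lemma~\ref{lem:slope} is at most $\omega/8$. With $c$ as in Lemma~\ref{lem:ray}, put
\[
\beta=c\,\psi(\omega/4)^{N+1+q}\,\varepsilon^\sigma.
\]
Let $C_1$ be $20$ times the constant in~\eqref{eq:energy}, and take $\delta\in(0,\omega/32]$ with
\begin{equation}\label{eq:delta}
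C_1\delta/\beta\le4^{-(N+\sigma+1)}.
\end{equation}
Next, take an integer $n\ge1$ with $2^{1-n}|Q_2|\le c_0\psi(\delta)^\kappa$, where $c_0$ and $\kappa$ are those of Lemma~\ref{lem:DG}. Finally, let $R=2^n\max\{2/\varepsilon,\,\delta^{-1/\sigma}\}$.

\medskip

\noindent\textsc{The alternative. } For $1\le j\le n$ let $r_j=2^j$ and $\ell_j=r_j/\varepsilon\le R/2$. We say that $j$ is \emph{low} if
\[
D_{\ell_je}u(0,0)\le\frac{m+M}2.
\]
After replacing $u$ by $-u$, if necessary, at least $n/2$ of the indices are low. We will show that in this case $v\le M-\delta$ in $Q_1$.

\medskip

\noindent\textsc{Decay across the scales. } Let $k=M-4\delta$, $k'=M-3\omega/8$, and
\[
X_j=\iint_{Q_{2^j}}(v-k)_+,\qquad1\le j\le n+1.
\]
If $j$ is low, Lemma~\ref{lem:slope} shows that $D_{\ell_je}u\le k'$ in $Q_{r_j}$. Since $k-k'\ge\omega/4$, Lemma~\ref{lem:ray} gives $\mathcal{N}_k\ge\beta r_j^{-\sigma}$ almost everywhere in $\{v>k\}\cap Q_{r_j}$. We apply Lemma~\ref{lem:energy} with $r=r_j$ and $r'=2r_j$. As $(v-k)_+\le4\delta$ and $R^{-\sigma}\le\delta r_j^{-\sigma}$, we obtain $\beta X_j\le C_1\delta X_{j+1}$. By~\eqref{eq:delta},
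\[
X_j\le4^{-(N+\sigma+1)}X_{j+1}\qquad\text{if }j\text{ is low.}
\]
For the other indices we just use $X_j\le X_{j+1}$. Since $X_{n+1}\le4\delta\,2^{n(N+\sigma)}|Q_2|$, it follows that
\[
X_1\le2^{-n(N+\sigma+1)}X_{n+1}\le4\delta\,2^{-n}|Q_2|.
\]
Therefore
\[
|\{v>M-2\delta\}\cap Q_2|\le2^{1-n}|Q_2|\le c_0\psi(\delta)^\kappa,
\]
and Lemma~\ref{lem:DG}, with levels $M-2\delta$ and $M-\delta$, ends the proof.
\qed

\section{Continuity of the gradient. Proof of Theorem~\ref{th:cont}}\label{sect-cont}

We assume the normalization~\eqref{eq:normal}.

\medskip

\noindent\textsc{Choice of the directions. } Define
\[
\lambda_e(r)=\inf_{0<s\le1}s^{-N}\int_{B_s(e)}\lambda(r,\theta)\,d\mu(\theta),
\]
a Borel function of $(r,e)$. Apply Lemma~\ref{lem:cover} to the measure $\lambda(r,\cdot)\mu$, for each $r$, and then use Fubini's theorem. We find that, for $\mu$-almost every $e$, we have $\lambda_e(r)>0$ for almost every $r$ such that $\lambda(r,e)>0$. Hence, for $\mu$-almost every $e\in\Sigma$ the function
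\[
\Gamma(r)=\int_0^r\min\{\lambda_e(r'),1\}\,dr'
\]
is strictly increasing. It satisfies~\eqref{eq:dir} with $q=1$ and
\[
\psi(s)=\min_{-1\le r\le1-s}\big(\Gamma(r+s)-\Gamma(r)\big)>0.
\]
By~\eqref{eq:Hl}, there are $N$ linearly independent directions with this property. They depend only on $\lambda$ and $\mu$. Let $e$ be one of them.

\medskip

\noindent\textsc{Modulus of continuity. } Let $R\ge4$ and $0<r\le1$, and consider $u_\ell$ with $\ell=r/(3R)$. It solves an equation of the form~\eqref{eq:P} in $Q_{3R}$. Its right-hand side has Lipschitz constant at most $R^{-\sigma}$, and the lower bound in~\eqref{eq:HG} holds for $|z|\le R$. We divide~\eqref{eq:diff}, with $\xi=he$, by $h$, and remove the jumps $|z|>R$. As $|\Delta_zv_h|\le2$, the resulting term~\eqref{eq:far} is bounded by $4\Lambda\mu(\Sp)R^{-\sigma}/\sigma$. Thus $u_\ell\in\mathcal{S}(R)$, with a constant $\Lambda_1$ that does not depend on $r$ or $R$.

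Given $\omega\in(0,2]$, let $\delta$ and $R$ be as in Proposition~\ref{pro:osc}. With oscillations understood in the essential sense, we have proved that
\[
\osc_{Q_r}\partial_eu\ge\omega\quad\Longrightarrow\quad\osc_{Q_{r/(3R)}}\partial_eu\le\osc_{Q_r}\partial_eu-\delta,\qquad0<r\le1.
\]
The oscillation in $Q_1$ is at most $2$. Hence it is smaller than $\omega$ in $Q_{(3R)^{-j}}$ if $j>2/\delta$.

This holds around every point, with constants that are locally uniform, so $\partial_eu$ coincides almost everywhere with a continuous function. Since $u$ is continuous, this function is its derivative in the direction $e$ at every point. Combining the $N$ directions, we obtain the continuity of $\nabla u$ and~\eqref{eq:modulus}.
\qed

\section{H\"older regularity. Proof of Theorem~\ref{th:holder}}\label{sect-holder}

We again assume~\eqref{eq:normal}. In this section constants depend only on $N,\sigma,\Lambda$ and $q$, unless otherwise stated.

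\medskip

\noindent\textsc{Intrinsic cylinders. } We will construct a decreasing sequence of convex bodies $\mathcal{C}_n$, starting from $\mathcal{C}_0=\overline{B_1}$. To each of them we associate
\[
W_n(z)=\max_{b,\,b'\in\mathcal{C}_n}(b-b')\cdot z,\qquad\kappa_n(\theta)=\esssup_{r\in\mathcal{C}_n\cdot\theta}\lambda(r,\theta),\qquad S_n=\int_{\Sp}\kappa_nW_n^\sigma\,d\mu.
\]
The width $W_n$ is a norm, $\mathcal{C}_n\cdot\theta$ is an interval of length $W_n(\theta)$, and $0<S_n<\infty$ by~\eqref{eq:Hl}. For a small $\eta>0$, to be chosen, we put
\[
\varepsilon_n=\eta^n\min\{1,S_0^{1/\sigma}\},\qquad\tau_n=\frac{\varepsilon_n^\sigma}{S_n},\qquad P_n=\{W_n(x)<\varepsilon_n\}\times(-\tau_n,0].
\]
Notice that $P_0\subset Q_1$. We claim that, for some $c_*\in(0,1)$, the sets can be chosen so that
\begin{equation}\label{eq:claim}
\nabla u\in\mathcal{C}_n\ \text{ a.e. in }P_n,\qquad W_{n}\ge\tfrac12W_{n-1},\qquad S_{n}\le(1-c_*)S_{n-1}.
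\end{equation}
The first property is true for $n=0$, and in fact in all of $\R^N\times I$.

The second line of~\eqref{eq:Hl'} implies
\begin{equation}\label{eq:kappa}
\kappa_n\ge\Lambda^{-1}(W_n/W_j)^{q-1}\kappa_j,\qquad j\le n.
\end{equation}
Hence, if $W_n\ge W_{n-1}/2$, then with $C_2=2^{q-1}\Lambda$ we have
\begin{equation}\label{eq:onestep}
\kappa_{n-1}\le C_2\kappa_n,\qquad S_{n-1}\le4C_2S_n,\qquad\tau_n\le4C_2\eta^\sigma\tau_{n-1}.
\end{equation}
We will take
\begin{equation}\label{eq:eta}
\eta\le\frac1{6NR},\qquad16C_2\eta^\sigma\le(6R)^{-\sigma},
\end{equation}
where $R\ge4$ is the constant of Proposition~\ref{pro:osc} for $\omega=2/N$ and for data $\Lambda_1$, $\psi$ to be found below. These data will not depend on $R$ or $\eta$. In particular, $\tau_n\le\tau_{n-1}/2$ and the cylinders are nested.

Suppose that $\mathcal{C}_0,\dots,\mathcal{C}_n$ have been constructed. By~\eqref{eq:kappa}, the directions where $\kappa_n=0$ are those where $\lambda(\cdot,\theta)=0$ almost everywhere. By~\eqref{eq:Hl'} they do not contribute to the equation, and we ignore them.

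\medskip

\noindent\textsc{Normalization. } By John's lemma~\cite{John}, there are a point $b$ and a symmetric positive definite matrix $T$ such that $\widetilde{\mathcal{C}}=T^{-1}(\mathcal{C}_n-b)$ satisfies $B_{1/N}\subset\widetilde{\mathcal{C}}\subset\overline{B_1}$. Then
\begin{equation}\label{eq:john}
\tfrac2N|Tz|\le W_n(z)\le2|Tz|,\qquad\|T^{-1}\|\le2^n,
\end{equation}
where the last bound follows from $W_n(z)\ge2^{1-n}|z|$. Let $\ell=\varepsilon_n/(6R)$, and define
\[
\tilde x=\frac{Tx}\ell,\qquad\tilde t=\frac{S_n\,t}{\ell^\sigma},\qquad\tilde u(\tilde x,\tilde t)=\frac{u(x,t)-b\cdot x}\ell.
\]
The cylinder $\widehat Q_R$ in the new variables corresponds to a subset of $P_n$. Thus $\nabla\tilde u=T^{-1}(\nabla u-b)\in\widetilde{\mathcal{C}}$ there, and $\tilde u$ is $1$-Lipschitz in $\tilde x$.

A jump $z=\rho\theta$ becomes $\tilde z=\tilde\rho\tilde\theta$, with $\tilde\theta=T\theta/|T\theta|$ and $\tilde\rho=\rho|T\theta|/\ell$. We have
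\[
D_{\tilde z}\tilde u=\frac{D_zu-b\cdot\theta}{|T\theta|},\qquad\frac{\ell^\sigma}{S_n}\,\kappa_n(\theta)\,d\nu(z)=\frac{d\tilde\rho}{\tilde\rho^{1+\sigma}}\,d\tilde\mu(\tilde\theta),
\]
where $\tilde\mu$ is the image of the measure $S_n^{-1}\kappa_n|T\theta|^\sigma\mu$ under the bijection $\theta\mapsto\tilde\theta$. By~\eqref{eq:john},
\[
1/4\le\tilde\mu(\Sp)\le N^2.
\]
For $r\in[-1,1]$ we define
\[
\tilde\lambda(r,\tilde\theta)=\frac{\lambda(b\cdot\theta+r|T\theta|,\theta)}{\kappa_n(\theta)}\quad\text{if }r\in\widetilde{\mathcal{C}}\cdot\tilde\theta,\qquad\tilde\lambda(r,\tilde\theta)=1\quad\text{otherwise}.
\]
Then $\tilde\lambda\le1$, after a change on a null set of values of $r$ for each $\tilde\theta$.

We check that $\int_J\tilde\lambda(r,\tilde\theta)\,dr\ge c|J|^q$ for every interval $J\subset[-1,1]$. If at least half of $J$ lies in $\widetilde{\mathcal{C}}\cdot\tilde\theta$, this follows from~\eqref{eq:Hl'}. Otherwise the integral is at least $|J|/2$. On the other hand, Lemma~\ref{lem:cover} provides a direction $e$ such that
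\begin{equation}\label{eq:e}
\tilde\mu(B_s(e))\ge cs^N,\qquad0<s\le1.
\end{equation}
Therefore $\tilde\mu$, $\tilde\lambda$ and $e$ satisfy~\eqref{eq:dir}, with $\Gamma(r)=\psi(r)=cr$ for a small constant $c$.

\medskip

\noindent\textsc{The rescaled function belongs to $\mathcal{S}(R)$. } For $0<h\le R$ let $\xi=\ell h\,T^{-1}e$. Then
\[
v_h:=D_{he}\tilde u=\frac{\Delta_\xi u-b\cdot\xi}{\ell h}.
\]
By~\eqref{eq:diff}, $v_h$ solves in $Q_R$ the linear equation with spectral measure $\tilde\mu$, kernel $K_h=K/\kappa_n(\theta)$, and right-hand side $\ell^\sigma S_n^{-1}\Delta_\xi f/(\ell h)$. By~\eqref{eq:john}, this right-hand side is bounded by
\[
2^n\ell^\sigma/S_n\le2^n\tau_nR^{-\sigma}\le R^{-\sigma}.
\]

If $|\tilde z|\le R$, all the points involved correspond to points of $P_n$, whose spatial section is convex. The quotients $D_zu$ then lie in $\mathcal{C}_n\cdot\theta$, and~\eqref{eq:Hl'} gives $K_h\le\Lambda$. Moreover $|z|\le2^n\ell R\le1\le R_0$, so~\eqref{eq:HG} implies~\eqref{eq:Klower} with $\tilde\lambda$.

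It remains to estimate the term~\eqref{eq:far} for $|\tilde z|>R$. Let $\tilde x\in B_R$ and
\[
R(2\eta)^{1-j}\le|\tilde z|<R(2\eta)^{-j},\qquad j\ge1.
\]
The points $\tilde x$, $\tilde x\pm\tilde z$ and their translates by $he$ have modulus less than $3|\tilde z|$. In the original variables they satisfy $W_n<6\ell|\tilde z|<(2\eta)^{-j}\varepsilon_n$. If $j\le n$, they therefore satisfy $W_{n-j}<\varepsilon_{n-j}$, and lie in $P_{n-j}$. If $j>n$, we use instead that $\nabla u\in\mathcal{C}_0$ everywhere. In both cases, with $i=(n-j)_+$, we deduce from~\eqref{eq:Hl'}, \eqref{eq:onestep} and~\eqref{eq:john} that
\[
K_h\le\Lambda\frac{\kappa_i}{\kappa_n}\le\Lambda C_2^j,\qquad|\Delta_{\tilde z}v_h|\le\frac{W_i(\xi)}{\ell h}\le2^{j+1},
\]
both at $\tilde x$ and at $\tilde x-\tilde z$. Hence the contribution of the long jumps is at most
\[
CR^{-\sigma}\sum_{j\ge1}(2C_2)^j(2\eta)^{\sigma(j-1)}\le CR^{-\sigma},
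\]
because $2C_2(2\eta)^\sigma\le1/2$ by~\eqref{eq:eta}. Thus $\tilde u\in\mathcal{S}(R)$, with $\Lambda_1$ and $\psi$ depending only on $N,\sigma,\Lambda$ and $q$, as announced.

\medskip

\noindent\textsc{Cutting a cap. } Let $[m,M]=\widetilde{\mathcal{C}}\cdot e$, so that $M-m\ge2/N$. By Proposition~\ref{pro:osc}, $\nabla\tilde u\in\widetilde{\mathcal{C}}'$ almost everywhere in $Q_1$, where $\widetilde{\mathcal{C}}'$ is one of the two sets
\[
\{y\in\widetilde{\mathcal{C}}:\ y\cdot e\le M-\delta\},\qquad\{y\in\widetilde{\mathcal{C}}:\ y\cdot e\ge m+\delta\}.
\]
We put $\mathcal{C}_{n+1}=b+T\widetilde{\mathcal{C}}'$. Since $\delta\le(M-m)/2$, the set $\widetilde{\mathcal{C}}'$ contains the image of $\widetilde{\mathcal{C}}$ under a homothety of ratio $1/2$. Hence $W_{n+1}\ge W_n/2$, and~\eqref{eq:onestep} holds for $n+1$.

In $P_{n+1}$ we have, by~\eqref{eq:john} and~\eqref{eq:eta},
\[
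|Tx|\le NW_{n+1}(x)<N\eta\varepsilon_n\le\ell,\qquad|t|<4C_2\eta^\sigma\tau_n\le\ell^\sigma/S_n.
\]
So $P_{n+1}$ corresponds to a subset of $Q_1$, and $\nabla u\in\mathcal{C}_{n+1}$ almost everywhere in it.

The widths of $\widetilde{\mathcal{C}}$ and $\widetilde{\mathcal{C}}'$ are $2$-Lipschitz functions of the direction, are at most $2$ on $\Sp$, and differ by $\delta$ in the direction $e$. Consequently
\[
W_{n+1}(\theta)\le(1-\delta/4)\,W_n(\theta)\qquad\text{if }|\tilde\theta-e|<\delta/8.
\]
Since $\kappa_{n+1}\le\kappa_n$ and $W_{n+1}\le W_n$ in all directions, \eqref{eq:john} and~\eqref{eq:e} give
\[
S_n-S_{n+1}\ge\big(1-(1-\delta/4)^\sigma\big)\,(2/N)^\sigma\,S_n\,\tilde\mu(B_{\delta/8}(e))\ge c_*S_n.
\]
This proves~\eqref{eq:claim}.

\medskip

\noindent\textsc{Conclusion. } Let $d_n$ be the diameter of $\mathcal{C}_n$. There is a unit vector $y_n$ such that $W_n(\theta)\ge d_n|y_n\cdot\theta|$ for all $\theta$. Using~\eqref{eq:kappa} with $j=0$,
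\[
(1-c_*)^nS_0\ge S_n\ge c\,d_n^{\,q-1+\sigma}\min_{|y|=1}\int_{\Sp}\kappa_0(\theta)\,|y\cdot\theta|^{q-1+\sigma}\,d\mu(\theta).
\]
The minimum is positive by~\eqref{eq:Hl}. Hence $d_n\le C(1-c_*)^{n/(q-1+\sigma)}$, where now $C$ depends also on $\lambda$ and $\mu$. Finally, $W_n(x)\le2|x|$ and $S_n\le S_0$, so $P_n$ contains $Q_{c\eta^n}$ for some $c=c(S_0,\sigma)>0$. We obtain $\osc_{Q_r}\nabla u\le Cr^\alpha$, with
\[
\alpha=\min\Big\{\frac12,\ \frac{\log(1-c_*)}{(q-1+\sigma)\log\eta}\Big\}.
\]
\qed

\section{Minimizers. Proofs of Theorems~\ref{th:min} and~\ref{th:example}}\label{sect-min}

The energy~\eqref{eq:J} of a Lipschitz function may be infinite. We say that $u$ is a \emph{local minimizer} of $\mathcal{J}$ in $\Omega$ if, for every $\varphi\in C_c^\infty(\Omega)$,
\[
\liminf_{R\to\infty}\int_{|z|<R}\int_{\R^N}\big(F(D_z(u+\varphi),\theta)-F(D_zu,\theta)\big)\,a(z)\,|z|^2\,dx\,d\nu(z)\ge0.
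\]
By convexity, stationary solutions to~\eqref{eq:weak} with $G=a\,\partial_rF$ and $f=0$ are local minimizers. Under~\eqref{eq:HF} the converse is true for the functions in Theorem~\ref{th:min}. Indeed, the integral above differs from its linear part in $\varphi$ by at most $C\iint(\Delta_z\varphi)^2\,dx\,d\nu<\infty$, and it suffices to replace $\varphi$ by $\pm\varepsilon\varphi$ and let $\varepsilon\to0$.

\medskip

\noindent\emph{Proof of Theorem~\ref{th:min}. } Let $\lambda$ be a Borel version of $\Lambda^{-1}\partial_r^2F$. After enlarging the constant $\Lambda$, the function $G=a\,\partial_rF$ satisfies~\eqref{eq:HG}, with $R_0=1$, and the first line of~\eqref{eq:Hl'}. Strict convexity means that $\Sigma=\Sp$, so~\eqref{eq:Hl} holds. In each case it is therefore enough to find an equation to which Theorems~\ref{th:cont} and~\ref{th:holder} apply.

(a) Here $u$ solves~\eqref{eq:P} with $f=0$. If $a\ge\Lambda^{-1}$ everywhere, we may take $R_0=\infty$ and let $r_0\to\infty$ in~\eqref{eq:modulus}.

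(b) The functional is strictly convex, coercive and lower semicontinuous in $L^2$, and finite at $g$. Hence it has a unique minimizer $u$. Let $L$ be the Lipschitz constant of $g$. For $\xi\in\R^N$ put $u^\xi=u(\cdot+\xi)$, which is the minimizer for the datum $g^\xi=g(\cdot+\xi)$, and $w=(u^\xi-u-L|\xi|)_+$. The functions $u+w$ and $u^\xi-w-L|\xi|$ are the maximum and the minimum of $u$ and $u^\xi-L|\xi|$. By the convexity of $F$,
\[
\mathcal{J}(u+w)+\mathcal{J}(u^\xi-w)\le\mathcal{J}(u)+\mathcal{J}(u^\xi).
\]
When $(u,u^\xi)$ is replaced by $(u+w,u^\xi-w)$, the sum of the two quadratic terms changes by $\int w\,(g^\xi-g-L|\xi|)\le0$. Thus $u+w$ is also a minimizer, and $w=0$. It follows that $u$ is Lipschitz. It solves~\eqref{eq:P} in $\R^N$ with the Lipschitz right-hand side $f=g-u$.

(c) Let $\overline{B_{3d}(x_0)}\subset\Omega$, and take a radial function $\chi\in C_c^\infty(B_d)$ with $0\le\chi\le1$ and $\chi=1$ in $B_{d/2}$. In $B_d(x_0)$, $u$ solves the equation with nonlinearity $\chi(z)\,\partial_rF(r,\theta)$ and right-hand side
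\[
f(x)=\int_{\R^N}\big(\partial_rF(D_{y-x}u(x),\theta)-\partial_rF(-D_{y-x}u(x),-\theta)\big)\,\frac{1-\chi(y-x)}{|y-x|^{N+\sigma-1}}\,dy,
\]
where $\theta=(y-x)/|y-x|$. Since $u$ is bounded, and Lipschitz near $x$, the integrand and its gradient in $x$ are bounded by $C(1+|y-x|)^{-N-\sigma}$. Hence $f$ is Lipschitz in $B_d(x_0)$. Apart from $f$, the equation involves only the values of $u$ in $B_{2d}(x_0)$. We may therefore replace $u$ by a Lipschitz extension of these values, and take $R_0=d/2$.
\qed

In the counterexample, a small variation of $u$ in the singular direction produces a force that balances the one created by the kink.

\medskip

\noindent\emph{Proof of Theorem~\ref{th:example}. } Let $U$ be a compactly supported Lipschitz function on $\R$, with $U(s)=|s|$ for $|s|\le1$, and put
\[
H(s)=\int_{\R}\frac{U(s+\rho)-U(s)}{|\rho|^{1+\sigma}}\,d\rho.
\]
This function is continuous, because $\sigma<1$. We choose $U$ outside $[-1,1]$ so that $H(0)=0$. For $0<|s|<1/2$, $U$ is affine in $(s-|s|,s+|s|)$, so the jumps $|\rho|<|s|/2$ do not contribute to $H$ near $s$. Hence $|H'(s)|\le C|s|^{-\sigma}$ almost everywhere, and $|H(s)|\le C|s|^{1-\sigma}$.

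Take $0\le\chi\in C_c^\infty((2,3))$ with $\int\chi^\beta=1$, and define $V$ on $(-1/2,1/2)$ by
\[
|V|^{\beta-1}V=-H.
\]
Then $|V'(s)|\le C|s|^{(1-\sigma)/\beta-1}$, which is bounded since $\beta\le1-\sigma$. We extend $V$ to a bounded Lipschitz function on $\R$, and set
\[
u(x)=U(x_2)+V(x_2)\,\chi(x_1),\qquad\Omega=(-1,1)\times(-1/2,1/2).
\]
This function is Lipschitz in $\R^2$ and equals $|x_2|$ in $\Omega$. As for the coefficient, we let $a(\rho e_1)=\rho^{\beta+\sigma}$ for $1\le\rho\le4$, $a(\rho e_1)=0$ for $\rho>4$, and $a=1$ elsewhere.

We compute the right-hand side of~\eqref{eq:weak} for $\varphi\in C_c^\infty(\Omega)$. On the vertical lines that meet $\Omega$ we have $u=U(x_2)$. Thus the direction $e_2$ contributes $-\int\varphi(x)H(x_2)\,dx$. In the direction $e_1$, the difference $\Delta_{\rho e_1}u(x)$ vanishes if $x+\rho e_1\in\Omega$. If $x\in\Omega$, it equals $V(x_2)\chi(x_1+\rho)$, which vanishes unless $1<\rho<4$. So this direction contributes
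\[
-\int\varphi(x)\,\big(|V|^{\beta-1}V\big)(x_2)\int_1^4\frac{\chi(x_1+\rho)^\beta}{\rho^{\beta+\sigma}}\,a(\rho e_1)\,d\rho\,dx=\int\varphi(x)H(x_2)\,dx.
\]
The two contributions cancel, and $u$ is a local minimizer in $\Omega$ by convexity.
\qed

\end{document}
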